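# Strongly self-absorbing actions and the spectrum of the representation ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a compact Lie group $G$, we classify the strongly self-absorbing $G$-C\*-algebras in the equivariant bootstrap class. Up to $KK^G$-equivalence they correspond to the generalization-closed subsets of $\operatorname{Spec}R(G)$. For isometrically shift-absorbing actions on Kirchberg algebras, this is a classification up to conjugacy. We deduce that a conjecture of Izumi and Ohara holds for every finite group and fails for every compact Lie group of positive dimension. Along the way we prove the stratification conjecture of Dell'Ambrogio and Martos, and we answer a question of Szabó: every strongly self-absorbing action is unitarily regular.

## 1. Introduction

An action $\gamma$ of a second countable locally compact group $G$ on a separable unital C\*-algebra $D$ is *strongly self-absorbing* if the following exist:

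- an isomorphism $\varphi:D\to D\otimes D$;
- a $(\gamma\otimes\gamma)$-cocycle $c$ with $\varphi\circ\gamma_g=\operatorname{Ad}(c_g)\circ(\gamma\otimes\gamma)_g\circ\varphi$;
- unitaries $v_n\in D\otimes D$ such that $v_n(x\otimes1)v_n^*\to\varphi(x)$ for all $x\in D$, and $v_n(\gamma\otimes\gamma)_g(v_n^*)\to c_g$ uniformly on compact sets.

This is the terminology of [Sz4]. In [Sz1–3] such actions are called semi-strongly self-absorbing. For compact $G$, a cocycle uniformly close to $1$ is a coboundary, by averaging. One can then take $c=1$, which gives the original definition.

Toms and Winter [TW] showed that the strongly self-absorbing Kirchberg algebras in the bootstrap class are $\mathcal O_2$, $\mathcal O_\infty$, and the tensor products of $\mathcal O_\infty$ with UHF algebras of infinite type. We determine the equivariant version of this list.

For compact $G$, let $\mathcal B_G\subset KK^G$ be the equivariant bootstrap class. An object $B$ of $KK^G$ is *compact* if $KK^G(B,-)$ preserves countable direct sums.

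**Conjecture** (Izumi–Ohara [IO, Conjecture A]). Let $G$ be compact and let $D\in\mathcal B_G$ be strongly self-absorbing. Let $T_D$ consist of the elements of $R(G)$ that become invertible in the ring $K_0^G(D)$. Then, for every compact object $B$, the unit map induces an isomorphism
$$T_D^{-1}KK^G_*(B,\mathbb C)\cong KK^G_*(B,D).$$

### Previous results

- Izumi and Ohara proved the conjecture for finite groups in which every element has prime-power order. For $U(1)$ and $SU(2)$ they proved it rationally, and also under the assumption $K_1^G(D)=0$.
- Dell'Ambrogio and Martos [DM] conjectured that $\mathcal B_G$ is stratified for every finite $G$. They proved this rationally, and also when all nontrivial elements have prime order. For finite $G$, the topological analogue for $KU_G$-modules is proved in [BCHNP], and [BD] relates bootstrap classes to $G$-spectra. We use neither of these two papers.
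- Szabó [Sz2] proved that equivariantly $\mathcal Z$-stable actions are unitarily regular, and that some strongly self-absorbing actions are not equivariantly $\mathcal Z$-stable. Whether all of them are unitarily regular was left open in [Sz2, Sz3].
- For torsion-free countable amenable groups, strongly outer actions on a strongly self-absorbing algebra are unique up to cocycle conjugacy. This is due to Gabe–Szabó [GS] in the purely infinite case and to Gardella [Ga] in the finite case.

### New results

A *Kirchberg action* will mean an isometrically shift-absorbing action on a Kirchberg algebra, in the sense of [GS]. For discrete groups this just means a pointwise outer action on a Kirchberg algebra. A set $U$ of prime ideals is *generalization-closed* if $\mathfrak p'\subset\mathfrak p\in U$ implies $\mathfrak p'\in U$. In §3 we attach a support $\operatorname{supp}X\subset\operatorname{Spec}R(G)$ to each $X\in\mathcal B_G$.

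**Theorem A.** *Let $G$ be a compact Lie group, possibly finite or disconnected.*

1. *The support of a strongly self-absorbing $D\in\mathcal B_G$ is generalization-closed. Two such algebras are $KK^G$-equivalent if and only if their supports agree, and the equivalence can then be chosen unit-preserving.*
2. *Every generalization-closed subset of $\operatorname{Spec}R(G)$ is the support of a strongly self-absorbing Kirchberg action in $\mathcal B_G$. This action is unique up to conjugacy.*

**Theorem B.** *The Izumi–Ohara conjecture holds for a compact Lie group $G$ if and only if $G$ is finite. If $\dim G>0$, there is a strongly self-absorbing $D\in\mathcal B_G$ with $K_1^G(D)\ne0$. For the circle, the underlying algebra can be taken to be $\mathcal O_\infty$.*

**Theorem C.** *Let $G$ be a compact Lie group. For $X,Y\in\mathcal B_G$,*
$$\operatorname{supp}(X\otimes Y)=\operatorname{supp}X\cap\operatorname{supp}Y,$$
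*and $X=0$ if and only if $\operatorname{supp}X=\emptyset$. The map $W\mapsto\{X:\operatorname{supp}X\subset W\}$ is a bijection from the subsets of $\operatorname{Spec}R(G)$ to the localizing tensor ideals of $\mathcal B_G$.*

**Theorem D.** *Every strongly self-absorbing action of a second countable locally compact group is unitarily regular.*

By [Sz2], Theorem D implies that absorption of any strongly self-absorbing action passes to equivariant extensions. In §7 we extend Theorem A to all countable amenable groups, with torsion allowed.

### Method

The starting point is an idea of Dadarlat and Winter [DW]. The approximately inner flip moves a homotopy of unitaries into another tensor factor, where it almost commutes with a prescribed finite set. This turns approximate unitary equivalences into homotopies, so that $D\to D\otimes D$ becomes invertible in $KK$-theory.

Their argument needs commutators of unitaries to be null-homotopic. Unitary regularity is the equivariant form of that hypothesis, and we show that it too follows from the flip. Strongly self-absorbing actions of compact groups are therefore idempotent objects of $KK^G$. We then classify all idempotents in $\mathcal B_G$.

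The support formalism is modelled on [Ne, BIK, BF], and the residue-field argument on [DS]. The reduction to cyclic subgroups uses ideas of Segal [Se] and Atiyah [At]; compare also [AK].

## 2. The flip and unitary regularity

An action $\gamma$ on $D$ is *unitarily regular* if, for every compact $K\subset G$ and $\varepsilon>0$, there is $\delta>0$ with the following property. Whenever unitaries $u,v$ are moved by at most $\delta$ under $K$, the commutator $[u,v]=uvu^*v^*$ is connected to $1$ through unitaries moved by at most $\varepsilon$ under $K$.

We write $\sim$ for homotopy of unitaries.

**Lemma 2.1.** *If $z,w$ are unitaries in a unital C\*-algebra and $wzw^*=z^*$, then $z\sim z^*$.*

*Proof.* Choose $f:\mathbb T\to\mathbb T$ of degree one such that $f-1$ is supported in a compact subset $L$ of the open upper semicircle. Choose a continuous $k:\mathbb T\to[0,1]$ supported in that semicircle, with $k|_L=1$. Put $b=wk(z)-k(z)w^*$, so that $b^*=-b$.

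We have $k(z)w^{\pm1}=w^{\pm1}k(z^*)$. If $h$ is a continuous function supported in $L$, then $k(z^*)h(z)=0$. Hence
$$b\,h(z)=w\,h(z),\qquad b\,w\,h(z)=-h(z).$$
So $V=e^{\pi b/2}$ satisfies $Vh(z)=wh(z)$. Writing $f-1=h_1\overline{h_2}$ with both $h_i$ supported in $L$, we obtain
$$Vf(z)V^*=wf(z)w^*=f(z^*).$$
Since $V\sim1$ and $f$ is homotopic to the identity, $z\sim f(z)\sim f(z^*)\sim z^*$. ∎

**Proof of Theorem D.** The isomorphisms $\varphi_m=\operatorname{Ad}(v_m^*)\circ\varphi$ converge pointwise to $x\mapsto x\otimes1$. They are equivariant up to cocycles that tend to $1$ uniformly on compact sets.

There are asymptotically invariant unitaries $w_m\in D\otimes D$ with $w_m(x\otimes1)w_m^*\to1\otimes x$ [Sz1, Theorem 4.6]. Let $w_m^{ij}\in D^{\otimes3}$ be the copy that moves leg $i$ to leg $j$. Conjugation by $w_m^{32}w_m^{21}w_m^{13}$ carries $x\otimes y\otimes1$ to $y\otimes x\otimes1$ in the limit. Applying $\mathrm{id}\otimes\varphi_m^{-1}$ gives asymptotically invariant unitaries in $D\otimes D$ that implement the flip in the limit.

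Fix a compact set $K\subset G$. For a unital $G$-algebra $(A,\alpha)$ define
$$A^\flat=\Big\{(a_n)\in\ell^\infty(A):\max_{g\in K}\|\alpha_g(a_n)-a_n\|\to0\Big\}\Big/c_0(A),\qquad \Gamma(A)=U(A^\flat)/U_0(A^\flat).$$
For $a,b\in D^\flat$, form $a\otimes b\in(D\otimes D)^\flat$ termwise. Apply the maps and unitaries above termwise, with $m=m(n)$ growing fast enough. This gives:

(a) For each $a\in D^\flat$ there is an isomorphism $D^\flat\to(D\otimes D)^\flat$ sending $a$ to $a\otimes1$. Hence $\Gamma(D)\cong\Gamma(D\otimes D)$, and for unitary $a$ the relation $a\otimes1\sim1$ implies $a\sim1$.

(b) For all $a,b\in D^\flat$, the elements $a\otimes b$ and $b\otimes a$ are unitarily equivalent in $(D\otimes D)^\flat$.

Let $u,v\in U(D^\flat)$. By (b), Lemma 2.1 applies to $z=u\otimes u^*$, so $u\otimes u^*\sim u^*\otimes u$. Multiplying by $u\otimes u$ gives $u^2\otimes1\sim1\otimes u^2$. Therefore
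$$[u^2,v]\otimes1\sim[1\otimes u^2,\;v\otimes1]=1.$$
By (a), all squares in $\Gamma(D)$ are central. The quotient of $\Gamma(D)$ by its centre has exponent at most two, so it is abelian. Thus all commutators are central in $\Gamma(D)$, and hence also in $\Gamma(D\otimes D)$.

By (b), the classes of $v\otimes1$ and $1\otimes v$ are conjugate. They therefore differ by a commutator, which is central. Since $u\otimes1$ commutes with $1\otimes v$, we get $[u,v]\otimes1\sim1$. By (a), $[u,v]\sim1$.

Suppose unitary regularity fails for some $K$ and $\varepsilon$. Counterexamples $u_n,v_n$ for $\delta=1/n$ define $u,v\in U(D^\flat)$. Write $[u,v]=\prod_{j=1}^l e^{ih_j}$ with $h_j\in D^\flat$ self-adjoint, and choose self-adjoint representatives $(h_{j,n})_n$. The paths $t\mapsto\prod_je^{ith_{j,n}}$, $t\in[0,1]$, are uniformly asymptotically $K$-invariant. Their endpoints are at distance $o(1)$ from $[u_n,v_n]$. Appending a short path gives a contradiction for large $n$. ∎

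**Corollary 2.2.** *If $G$ is compact and $D$ is a strongly self-absorbing $G$-algebra, then $\mathrm{id}\otimes1:D\to D\otimes D$ is a $KK^G$-equivalence.*

*Proof.* For compact $G$, Szabó's equivariant form [Sz2] of [DW, Theorem 2.2] reads as follows. Suppose $D$ is strongly self-absorbing and unitarily regular, and $A$ is a unital $G$-algebra absorbing $D$. Then for any unital equivariant homomorphisms $\sigma,\tau:D\to A$ there is a continuous path of invariant unitaries $(w_t)_{t\geq0}$ with $w_0=1$ and $\operatorname{Ad}(w_t)\circ\sigma\to\tau$ pointwise.

By Theorem D, this applies to $\mathrm{id}\otimes1$ and an equivariant isomorphism $D\to D\otimes D$. So these two maps are equivariantly homotopic. ∎

## 3. Supports

In §§3–6, $G$ is a compact Lie group and $R=R(G)$, unless stated otherwise. This ring is finitely generated [Se]. As a ring of characters, it is reduced and torsion-free.

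### Background

The category $KK^G$ is triangulated and has countable direct sums [MN]. Its tensor product is exact and preserves sums in each variable, and its unit is $\mathbf 1=\mathbb C$. The functor $K_*^G=KK_*^G(\mathbf 1,-)$ preserves sums and has countable values. We have $K_0^G(\mathbf 1)=R$ and $K_1^G(\mathbf 1)=0$. The ring $R$ acts centrally on all objects, and its action on $X\otimes Y$ can be computed in either factor.

A *localizing* subcategory is a triangulated subcategory closed under countable sums, and hence under summands. We write $\operatorname{Loc}(\cdot)$ for the one generated by given objects. On $\operatorname{Loc}(\mathbf 1)$, the functor $K_*^G$ detects isomorphisms.

By definition, $\mathcal B_G$ is the localizing subcategory generated by the algebras $\operatorname{Ind}_H^GM_n$, where $H$ is a closed subgroup acting on $M_n$. These classes are preserved by tensor products, restriction and induction [DEM, §3.1]. Restriction and induction are exact and preserve sums, and
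$$\operatorname{Ind}_H^G(\operatorname{Res}_HX\otimes Y)\cong X\otimes\operatorname{Ind}_H^GY. \tag{1}$$

We use two standard facts about a sequence $X_0\to X_1\to\cdots$. For compact $B$,
$$KK_*^G(B,\operatorname{hocolim}X_n)=\varinjlim KK_*^G(B,X_n).$$
Also, by the $3\times3$ lemma, the cone of $X_0\to\operatorname{hocolim}X_n$ lies in the localizing subcategory generated by the cones of the maps $X_0\to X_n$.

### Koszul objects

For $r\in R$, put $X/r=X\otimes\operatorname{cone}(r:\mathbf 1\to\mathbf 1)$. Iterating defines $X/\underline r$ for a finite list $\underline r$.

For a multiplicative set $T\subset R$, let $\mathbf 1[T^{-1}]$ be the homotopy colimit of a sequence $\mathbf 1\to\mathbf 1\to\cdots$ of elements of $T$ in which each element occurs infinitely often. Put $X[T^{-1}]=X\otimes\mathbf 1[T^{-1}]$. We write $X_{\mathfrak p}$ when $T=R\setminus\mathfrak p$.

**(P1)** For compact $B$ we have $KK_*^G(B,X[T^{-1}])=T^{-1}KK_*^G(B,X)$. Since $\mathbf 1[T^{-1}]\in\operatorname{Loc}(\mathbf 1)$, it follows that $T$ acts invertibly on $\mathbf 1[T^{-1}]$, and so on $X[T^{-1}]$. The cone of $X\to X[T^{-1}]$ lies in $\operatorname{Loc}(X/t:t\in T)$. In particular, this map is invertible if $T$ acts invertibly on $X$.

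**(P2)** The element $r^2$ acts as zero on $X/r$. If $r^n$ acts as zero on $X$, then $X\in\operatorname{Loc}(X/r)$. Indeed, $X$ is then a summand of $X/r^n$, which lies in $\operatorname{Loc}(X/r)$ by the octahedral axiom.

Call $Y$ *$\mathfrak p$-primary* if the elements of $\mathfrak p$ act nilpotently on $Y$ and all other elements act invertibly. A *Koszul object at $\mathfrak p$* is an object
$$\kappa_{\mathfrak p}=\mathbf 1_{\mathfrak p}/\underline r,$$
where $\underline r$ is a finite list in $\mathfrak p$ and the ideal $\underline rR_{\mathfrak p}$ has radical $\mathfrak pR_{\mathfrak p}$. It is $\mathfrak p$-primary. Applying Nakayama's lemma once for each entry of $\underline r$ shows that $K_*^G(\kappa_{\mathfrak p})\ne0$.

For a closed subgroup $H$, we say that a prime of $R(H)$ *lies over* its inverse image in $R$.

**(P3)** Let $Y\in KK^H$ be $\mathfrak q$-primary. If $\mathfrak q$ lies over $\mathfrak p$, then $Y\in\operatorname{Loc}(Y\otimes\operatorname{Res}_H\kappa_{\mathfrak p})$, by (P1) and (P2). Otherwise $Y\otimes\operatorname{Res}_H\kappa_{\mathfrak p}=0$, since some element acts on it both nilpotently and invertibly.

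For a localizing subcategory $\mathcal L$, it follows from (P3) with $H=G$ that the condition $X\otimes\kappa_{\mathfrak p}\in\mathcal L$ does not depend on the choice of Koszul object. Define
$$\operatorname{supp}X=\{\mathfrak p\in\operatorname{Spec}R: X\otimes\kappa_{\mathfrak p}\neq0\}.$$
From (P1)–(P3) we obtain
$$\operatorname{supp}\kappa_{\mathfrak p}=\{\mathfrak p\},\qquad \operatorname{supp}(\mathbf 1/\underline r)=V(\underline r),\qquad \operatorname{supp}\mathbf 1[T^{-1}]=\{\mathfrak p:\mathfrak p\cap T=\emptyset\}.$$

**Lemma 3.1.** *If $\mathcal L$ is localizing and $X\notin\mathcal L$, then $X\otimes\kappa_{\mathfrak p}\notin\mathcal L$ for some $\mathfrak p$.*

*Proof.* Among the lists $\underline r$ with $X/\underline r\notin\mathcal L$, choose one for which the ideal $I=(\underline r)$ is maximal. This is possible because the empty list qualifies and $R$ is noetherian. Put $Y=X/\underline r$.

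If $s\notin I$, then $Y/s\in\mathcal L$ by maximality. If $s\in I$, then $s$ acts nilpotently on $Y$, so $Y/s\notin\mathcal L$ by (P2). Hence
$$R\setminus I=\{s:Y/s\in\mathcal L\}.$$
This set contains $1$, and it is multiplicatively closed by the octahedral axiom. So $I$ is a prime $\mathfrak p$. By (P1), the cone of $Y\to Y_{\mathfrak p}$ lies in $\mathcal L$. Therefore $X\otimes\kappa_{\mathfrak p}=Y_{\mathfrak p}\notin\mathcal L$. ∎

## 4. Stratification

A *primitive pair* in $G$ is a pair $(S,\mathfrak q)$, where $S$ is a closed abelian subgroup and $\mathfrak q$ is a prime of $R(S)=\mathbb Z[\widehat S]$ such that $1-\chi\notin\mathfrak q$ for every nontrivial character $\chi$. We write $k(\mathfrak q)$ for the residue field. The next lemma is essentially due to Segal.

**Lemma 4.1.** *If $(S,\mathfrak q)$ is primitive, then $R(S)_{\mathfrak q}$ is a regular local ring and $S$ has a topological generator. Primitive pairs lying over the same prime of $R$ are conjugate in $G$.*

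*Proof.* The finitely generated group $\widehat S$ embeds in $k(\mathfrak q)^\times$. Hence $\widehat S\cong\mathbb Z^d\times\mathbb Z/n$ with $n\notin\mathfrak q$. So $S\cong\mathbb T^d\times\mathbb Z/n$ has a topological generator. The ring $R(S)_{\mathfrak q}$ is a localization of the smooth $\mathbb Z$-algebra $\mathbb Z[1/n][\widehat S]$, so it is regular.

Let $(S_1,\mathfrak q_1)$ and $(S_2,\mathfrak q_2)$ be primitive pairs over $\mathfrak p$. Embed their residue fields, over $k(\mathfrak p)$, in a common field $k$. This gives homomorphisms $f_i:R(S_i)\to k$ with kernels $\mathfrak q_i$, whose composites with restriction from $R$ agree.

The subgroup of $k^\times$ generated by the groups $f_i(\widehat{S_i})$ is finitely generated and has cyclic torsion. It therefore admits an injective homomorphism $j$ into $\mathbb T$. By Pontryagin duality there are $s_i\in S_i$ with
$$j(f_i(\chi))=\chi(s_i)\qquad(\chi\in\widehat{S_i}).$$
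Since $j\circ f_i$ is injective on $\widehat{S_i}$, the element $s_i$ topologically generates $S_i$.

Let $V$ be a finite-dimensional representation of $G$, with weights $\chi_{i,1},\dots,\chi_{i,m}$ on $S_i$. The image of $\sum_a[\Lambda^aV]x^a\in R[x]$ in $k[x]$ equals $\prod_l(1+f_i(\chi_{i,l})x)$, for both $i=1$ and $i=2$. So the two multisets $\{f_i(\chi_{i,l})\}_l$ coincide. Applying $j$ gives $\operatorname{tr}V(s_1)=\operatorname{tr}V(s_2)$.

Characters separate conjugacy classes, so after conjugating we may assume $s_1=s_2$. Then $S_1=S_2$ and $f_1=f_2$, whence $\mathfrak q_1=\mathfrak q_2$. ∎

For a localizing tensor ideal $\mathcal L$ of $\mathcal B_G$ and a closed subgroup $H$, put
$$\mathcal L_H=\{Z\in\mathcal B_H:\operatorname{Ind}_H^G(Z\otimes W)\in\mathcal L\text{ for all }W\in\mathcal B_H\}.$$
This is a localizing tensor ideal of $\mathcal B_H$, and $\mathcal L_G=\mathcal L$. By (1), we have $\operatorname{Res}_H\mathcal L\subset\mathcal L_H$, and $\operatorname{Ind}_H^S\mathcal L_H\subset\mathcal L_S$ whenever $H\subset S$.

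**Lemma 4.2.** *If $X\in\mathcal B_G\setminus\mathcal L$, there is a primitive pair $(S,\mathfrak q)$ with $\operatorname{Res}_SX\otimes\kappa_{\mathfrak q}\notin\mathcal L_S$.*

*Proof.* Closed subgroups of $G$ satisfy the descending chain condition. Choose $S$ minimal such that $Y=\operatorname{Res}_SX\notin\mathcal L_S$. For every proper closed subgroup $H\subset S$,
$$Y\otimes C(S/H)\cong\operatorname{Ind}_H^S\operatorname{Res}_HX\in\mathcal L_S.$$

Let $M$ be a closed smooth $S$-manifold without fixed points. It is a finite $S$-CW complex [Il]. So $C(M)$ is obtained by finitely many extensions from algebras $C_0(\mathbb R^n)\otimes C(S/H)$ with $H\neq S$. These extensions are equivariantly semisplit, by nuclearity and averaging, so they give exact triangles. Hence
$$Y\otimes C(M)\in\mathcal L_S. \tag{2}$$

Suppose $S$ is nonabelian. Take an irreducible representation $V$ of dimension greater than one, and let $M=\mathbb P(V)$. This manifold has no fixed points. Its Dolbeault operator has equivariant index $\sum_i(-1)^i[H^i(M,\mathcal O)]=1\in R(S)$. The Dolbeault class is therefore a left inverse of the unit $\mathbf 1\to C(M)$. So $Y$ is a summand of $Y\otimes C(M)$, contradicting (2). Thus $S$ is abelian.

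For a nontrivial character $\chi$, let $M$ be the unit circle in $\mathbb C_\chi$. It has no fixed points. Equivariant Bott periodicity, applied to the disc and its boundary, identifies $C(M)$ with the cone of the Euler class. Up to a unit, that class is $1-\chi$. So (2) gives $Y/(1-\chi)\in\mathcal L_S$.

By Lemma 3.1, choose $\mathfrak q$ with $Y\otimes\kappa_{\mathfrak q}\notin\mathcal L_S$. If $1-\chi\in\mathfrak q$ for some nontrivial $\chi$, then (P2) gives
$$Y\otimes\kappa_{\mathfrak q}\in\operatorname{Loc}\big(Y/(1-\chi)\otimes\kappa_{\mathfrak q}\big)\subset\mathcal L_S,$$
a contradiction. So $(S,\mathfrak q)$ is primitive. ∎

**Corollary 4.3.** *Over every prime of $R$ there lies a primitive pair. If $H$ is a closed subgroup and $X\in\mathcal B_G$, then $\operatorname{supp}\operatorname{Res}_HX$ is the preimage of $\operatorname{supp}X$ in $\operatorname{Spec}R(H)$.*

*Proof.* Let $\mathfrak p\in\operatorname{supp}X$. Apply Lemma 4.2 to $X\otimes\kappa_{\mathfrak p}$ and $\mathcal L=0$. We get a primitive pair with
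$$\operatorname{Res}_SX\otimes\operatorname{Res}_S\kappa_{\mathfrak p}\otimes\kappa_{\mathfrak q}\ne0.$$
Then $\mathfrak q\in\operatorname{supp}\operatorname{Res}_SX$, and $\mathfrak q$ lies over $\mathfrak p$ by (P3). Taking $X=\mathbf 1$ proves the first assertion.

By Lemma 4.1, we have $\mathfrak q\in\operatorname{supp}\operatorname{Res}_SX$ for every primitive pair over $\mathfrak p$. Conversely, if $\mathfrak q\in\operatorname{supp}\operatorname{Res}_SX$ lies over $\mathfrak p$, then (P3) applied to $\operatorname{Res}_SX\otimes\kappa_{\mathfrak q}$ gives $\mathfrak p\in\operatorname{supp}X$. So membership in the support can be tested at any primitive pair over the given prime.

Finally, a primitive pair in $H$ over a prime of $R(H)$ is also a primitive pair in $G$ over the image of that prime. Testing at this pair proves the second assertion. ∎

**Lemma 4.4.** *Let $(S,\mathfrak q)$ be primitive and $X\in\mathcal B_S$. Then $X_{\mathfrak q}\in\operatorname{Loc}(\mathbf 1)$. If $\kappa=\mathbf 1_{\mathfrak q}/\underline r$, where $\underline r$ is a list in $\mathfrak q$ forming a regular system of parameters of $R(S)_{\mathfrak q}$, then $X\otimes\kappa$ is a direct sum of copies of $\kappa$ and $\Sigma\kappa$.*

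*Proof.* For the first claim it suffices to treat $X=\operatorname{Ind}_H^SM_n$.

If $H\ne S$, choose a nontrivial character $\chi$ that is trivial on $H$. By (1), $1-\chi$ acts as zero on $X$. Since $1-\chi\notin\mathfrak q$, we get $X_{\mathfrak q}=0$.

If $H=S$, pull back $U(n)\to PU(n)$ along the action. The resulting compact group is topologically generated by its central circle and one further element, so it is abelian. By Pontryagin duality the circle splits off. The action thus comes from a unitary representation, and $X\cong\mathbf 1$ by Morita equivalence. This proves the first claim.

Each $r_i$ is a non-zero-divisor in $R(S)_{\mathfrak q}$. So $K_0^S(\mathbf 1_{\mathfrak q}/r_i)=R(S)_{\mathfrak q}/(r_i)$ and $K_1^S(\mathbf 1_{\mathfrak q}/r_i)=0$. The long exact sequence gives an injection
$$KK^S(\mathbf 1/r_i,\mathbf 1_{\mathfrak q}/r_i)\hookrightarrow R(S)_{\mathfrak q}/(r_i).$$
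Hence $r_i$ annihilates the canonical map $\mathbf 1/r_i\to\mathbf 1_{\mathfrak q}/r_i$. That map becomes invertible after localizing at $\mathfrak q$. So $r_i$ acts as zero on $\mathbf 1_{\mathfrak q}/r_i$, and therefore on $\kappa$.

It follows that each map in
$$\kappa\to\kappa/r_1\to\cdots\to\kappa/\underline r\cong\kappa\otimes\kappa$$
is split injective. The composite is $\mathrm{id}\otimes\eta$, where $\eta:\mathbf 1\to\kappa$ is the canonical map. Let $\mu$ be a left inverse of the composite.

Since $\underline r$ is a regular sequence, $K_*^S(\kappa)=k(\mathfrak q)\eta$. Moreover, $K_*^S(X\otimes\kappa)$ is a countable graded $k(\mathfrak q)$-vector space. Choose a homogeneous basis $x_j:\Sigma^{n_j}\mathbf 1\to X\otimes\kappa$. The morphism
$$(\mathrm{id}_X\otimes\mu)\circ(x_j\otimes\mathrm{id}_\kappa):\Sigma^{n_j}\kappa\to X\otimes\kappa$$
sends $\eta$ to $x_j$. So the sum of these morphisms is an isomorphism on $K_*^S$. Its source and target lie in $\operatorname{Loc}(\mathbf 1)$, so it is invertible. ∎

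**Proof of Theorem C.** Lemma 3.1 shows that nonzero objects have nonempty support.

The inclusion $\operatorname{supp}(X\otimes Y)\subset\operatorname{supp}X\cap\operatorname{supp}Y$ is clear. By Corollary 4.3, the reverse inclusion can be checked at a primitive pair. Suppose $X\otimes\kappa$ and $Y\otimes\kappa$ are nonzero there. By Lemma 4.4, $Y\otimes X\otimes\kappa$ is a nonempty sum of suspensions of $Y\otimes\kappa$, so it is nonzero.

For $W\subset\operatorname{Spec}R$, the objects supported in $W$ form a localizing tensor ideal. It contains $\kappa_{\mathfrak p}$ exactly when $\mathfrak p\in W$. This proves injectivity.

For surjectivity, let $\mathcal L$ be a localizing tensor ideal and put $W=\bigcup_{X\in\mathcal L}\operatorname{supp}X$. Suppose $\operatorname{supp}Y\subset W$ but $Y\notin\mathcal L$. Lemma 4.2 gives a primitive pair $(S,\mathfrak q)$, over some $\mathfrak p$, with $\operatorname{Res}_SY\otimes\kappa\notin\mathcal L_S$. Here we take $\kappa$ as in Lemma 4.4. Then $\kappa\notin\mathcal L_S$ and $\mathfrak p\in\operatorname{supp}Y$.

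Choose $X\in\mathcal L$ with $\mathfrak p\in\operatorname{supp}X$. By Corollary 4.3 and Lemma 4.4, a suspension of $\kappa$ is a summand of $\operatorname{Res}_SX\otimes\kappa\in\mathcal L_S$. This is a contradiction. ∎

**Corollary 4.5** (the conjecture of [DM]). *For finite $G$, the Balmer spectrum of the compact objects of $\mathcal B_G$ is $\operatorname{Spec}R$, and the Balmer–Favi support classifies the localizing tensor ideals of $\mathcal B_G$.*

*Proof.* The rigid compact objects $C(G/H)$ generate $\mathcal B_G$ [MNa, Corollary 3.3], and morphism groups between compact objects are finitely generated. For compact $X$, Nakayama's lemma identifies $\operatorname{supp}X$ with the support of the $R$-module $KK_*^G(X,X)$. So this set is closed. Every closed set is the support of some $\mathbf 1/\underline r$.

A thick ideal $\mathcal J$ of compact objects is the compact part of $\operatorname{Loc}(\mathcal J)$, by the countable form of Neeman's localization theorem [De, §2]. By Theorem C, thick ideals therefore correspond to specialization-closed subsets. Now [Ba, Theorem 5.2] identifies the spectrum with $\operatorname{Spec}R$.

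For a specialization-closed set $V$, consider the Balmer–Favi triangle $e_V\to\mathbf 1\to f_V$. The object $e_V$ is built from compact objects supported in $V$, and tensoring with $f_V$ kills those objects. So $\operatorname{supp}e_V=V$, and $\operatorname{supp}f_V$ is the complement of $V$. The Balmer–Favi object at $\mathfrak p$ therefore has support $\{\mathfrak p\}$. By the tensor formula, the two notions of support agree. ∎

## 5. Idempotents and classification

An *idempotent* is a morphism $\eta:\mathbf 1\to E$ such that $\mathrm{id}_E\otimes\eta$ is invertible. Equivalently, $E\otimes F=0$, where $F$ is the fibre of $\eta$.

For any $\eta:\mathbf 1\to E$ in $\mathcal B_G$, the supports of $E$ and $F$ cover $\operatorname{Spec}R$. By Theorem C, $\eta$ is an idempotent exactly when these supports are disjoint.

We use the following standard construction, which works for any second countable locally compact group.

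**Lemma 5.1.** *Let $\mathcal C$ be a countable set of compact objects of $KK^G$ such that each functor $KK_*^G(C,-)$, $C\in\mathcal C$, has countable values. Then there is an exact triangle $F\to\mathbf 1\to E$ with $F\in\operatorname{Loc}(\mathcal C)$ and $KK_*^G(C,E)=0$ for all $C\in\mathcal C$.*

*Proof.* Let $E_0=\mathbf 1$. Let $E_{n+1}$ be the cone of the sum of all morphisms $\Sigma^iC\to E_n$, for $C\in\mathcal C$ and $i=0,1$. Put $E=\operatorname{hocolim}E_n$, and apply the two facts on homotopy colimits from §3. ∎

For each prime $\mathfrak p$, put $C_{\mathfrak p}=\mathbf 1/\underline r$ for some list $\underline r$ generating $\mathfrak p$. Its localization at $\mathfrak p$ is a Koszul object.

Each of the conditions $KK_*^G(Y/r,X)=0$ and $KK_*^G(Y,X/r)=0$ says that $r$ acts invertibly on $KK_*^G(Y,X)$. Moving one entry of $\underline r$ at a time gives
$$KK_*^G(C_{\mathfrak p},X)=0\iff K_*^G(X\otimes C_{\mathfrak p})=0. \tag{3}$$

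**Proposition 5.2.** *Support gives a bijection from the idempotents in $\mathcal B_G$, up to unit-preserving isomorphism, to the generalization-closed subsets of $\operatorname{Spec}R$. All these idempotents lie in $\operatorname{Loc}(\mathbf 1)$.*

*Proof.* **The support is generalization-closed.** Let $E$ be an idempotent with fibre $F$, let $\mathfrak p\in\operatorname{supp}E$, and let $\mathfrak p'\subsetneq\mathfrak p$. Since $R$ has finite Krull dimension, we may assume that no prime lies strictly between them.

Put $C=C_{\mathfrak p'}$ and choose $s\in\mathfrak p\setminus\mathfrak p'$. Then $(\mathbf 1_{\mathfrak p}\otimes C)/s$ is a Koszul object at $\mathfrak p$, so its tensor product with $F$ vanishes. Hence $s$ acts invertibly on $K_*^G(F\otimes C)_{\mathfrak p}$.

Let $N$ be the image of $K_*^G(F\otimes C)$ in the finitely generated module $K_*^G(C)$. Then $sN_{\mathfrak p}=N_{\mathfrak p}$. Nakayama's lemma gives $N_{\mathfrak p}=0$, and so $N_{\mathfrak p'}=0$. Thus the nonzero module $K_*^G(\kappa_{\mathfrak p'})=K_*^G(C)_{\mathfrak p'}$ injects into $K_*^G(E\otimes\kappa_{\mathfrak p'})$. So $\mathfrak p'\in\operatorname{supp}E$.

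**Injectivity.** Let $E,E'$ be idempotents with the same support and with fibres $F,F'$. Then $E\otimes F'=0=F\otimes E'$ by Theorem C. So the unit-preserving maps $E\to E\otimes E'\leftarrow E'$ are invertible.

**Surjectivity.** Let $U$ be generalization-closed. Apply Lemma 5.1 to $\{C_{\mathfrak p}:\mathfrak p\notin U\}$. Then $E,F\in\operatorname{Loc}(\mathbf 1)$. For $\mathfrak p\notin U$, the set $V(\mathfrak p)$ is disjoint from $U$. So $\operatorname{supp}F$ is disjoint from $U$.

For $\mathfrak p\notin U$, (3) gives $K_*^G(E\otimes C_{\mathfrak p})=0$. Hence $E\otimes C_{\mathfrak p}=0$ and $\mathfrak p\notin\operatorname{supp}E$. So $E$ is an idempotent with support $U$. ∎

To realize idempotents by actions, we use the following results of Gabe and Szabó [GS, §§3, 5, 6]. They hold for every amenable second countable locally compact group.

**(K1)** Every action on a separable nuclear C\*-algebra is $KK^G$-equivalent to a Kirchberg action $\beta$ that is *strongly stable*, meaning conjugate to $\beta\otimes\mathrm{id}_{\mathcal K}$.

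**(K2)** Let $A$ be a separable nuclear $G$-algebra and $(B,\beta)$ a strongly stable Kirchberg action. Every element of $KK^G(A,B)$ is represented by an embedding that is equivariant for some cocycle perturbation of $\beta$.

**(K3)** A unit-preserving $KK^G$-equivalence between unital Kirchberg actions is induced by a cocycle conjugacy. If $G$ is compact, it is induced by a conjugacy.

**(K4)** Two unital cocycle embeddings between unital Kirchberg actions that have the same $KK^G$-class are asymptotically unitarily equivalent as cocycle morphisms.

Isometric shift-absorption is a property of the action on the central sequence algebra. It is preserved by cocycle perturbations, by invariant full corners, and by tensor products of unital Kirchberg actions.

By (K1) and (K2), a $KK^G$-morphism between nuclear algebras is isomorphic to the class of an equivariant homomorphism between nuclear algebras. The mapping cone of that homomorphism is nuclear. So the objects $KK^G$-equivalent to nuclear algebras form a localizing subcategory.

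**Proposition 5.3.** *Let $G$ be an amenable second countable locally compact group. Let $\eta:\mathbf 1\to E$ be an idempotent, with $E$ equivalent to a nuclear $G$-algebra. Then $\eta$ is isomorphic to the unit map of a strongly self-absorbing Kirchberg action.*

*Proof.* By (K1), we may assume that $E$ is a strongly stable Kirchberg action. By (K2), after a cocycle perturbation, $\eta$ is represented by a nonzero invariant projection $p$.

The corner $D=pEp$ is a unital Kirchberg action. Its inclusion in $E$ is a $KK^G$-equivalence that carries the unit class to $\eta$. So $\mathrm{id}\otimes1:D\to D\otimes D$ is a unit-preserving $KK^G$-equivalence. By (K3) and (K4), it is asymptotically unitarily equivalent to a cocycle conjugacy. Hence $D$ is strongly self-absorbing. ∎

**Proof of Theorem A.** By Corollary 2.2, the unit map of a strongly self-absorbing $G$-algebra is an idempotent. Part (1) now follows from Proposition 5.2. Existence in part (2) follows from Propositions 5.2 and 5.3, since objects of $\operatorname{Loc}(\mathbf 1)$ are equivalent to nuclear algebras. Uniqueness follows from part (1) and (K3). ∎

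For trivial $G$, the empty set corresponds to $\mathcal O_2$. The other generalization-closed subsets of $\operatorname{Spec}\mathbb Z$ give the rest of the Toms–Winter list.

## 6. The Izumi–Ohara conjecture

**Lemma 6.1.** *If $G$ is finite, every closed subset of $\operatorname{Spec}R$ has the form $V(r)$ for a single element $r\in R$.*

*Proof.* The ring $R$ is reduced, and it is free of finite rank over $\mathbb Z$. Its normalization $O$ is a finite product of rings of integers of number fields, and $NO\subset R$ for some integer $N\geq1$.

Let $I\subset R$ be an ideal. By finiteness of class groups, $I^hO=xO$ for some $h\ge1$ and $x\in O$. Choose $k$ large and sufficiently divisible. Then $x^k$ maps to an idempotent $e$ of the finite ring $O/NO$. Also, the image of $I^{hk}$ in the finite ring $R/NO$ is generated by an idempotent $e'$.

The idempotents $e$ and $e'$ generate the same ideal of $O/NO$, so they are equal. Hence $r=x^k$ lies in $R$. Since $\operatorname{Spec}O\to\operatorname{Spec}R$ is surjective, $V(r)=V(I)$. ∎

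**Proof of Theorem B.** *Finite groups.* Let $D\in\mathcal B_G$ be strongly self-absorbing. Put $U=\operatorname{supp}D$ and
$$T=\{r\in R:V(r)\cap U=\emptyset\}.$$
This is a saturated multiplicative set. If $\mathfrak p\notin U$, then $V(\mathfrak p)$ is disjoint from $U$. By Lemma 6.1 it equals $V(r)$ for some $r$, and then $r\in T\cap\mathfrak p$. Therefore
$$U=\{\mathfrak p:\mathfrak p\cap T=\emptyset\}=\operatorname{supp}\mathbf 1[T^{-1}].$$

By (P1), $\mathbf 1\to\mathbf 1[T^{-1}]$ is an idempotent. Proposition 5.2 gives a unit-preserving equivalence $D\cong\mathbf 1[T^{-1}]$. The elements of $R$ that act invertibly on $K_0^G(D)=T^{-1}R$ are exactly those of $T$, so $T_D=T$. The conjectured formula is now (P1).

*Positive dimension.* Here $R\otimes\mathbb Q$ is an infinite-dimensional, finitely generated algebra, so it has positive Krull dimension. Since $R$ is reduced and torsion-free, generic smoothness gives a nonempty open subset of $\operatorname{Spec}R$ that is smooth over $\mathbb Z$ of positive relative dimension. Hence there is a prime $\mathfrak p$ such that $R_{\mathfrak p}$ is regular of dimension two. Choose $a,b\in\mathfrak p$ forming a regular system of parameters.

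Let $F_a$ be the fibre of $\mathbf 1\to\mathbf 1[a^{-1}]$, and define $F_b$ in the same way. Put $F=F_a\otimes F_b$, and let $E$ be the cone of the natural map $F\to\mathbf 1$.

If a prime $\mathfrak r$ contains both $a$ and $b$, then $F\otimes\kappa_{\mathfrak r}\to\kappa_{\mathfrak r}$ is invertible. Otherwise $F\otimes\kappa_{\mathfrak r}=0$. So $E\in\operatorname{Loc}(\mathbf 1)$ is an idempotent with support $\operatorname{Spec}R\setminus V(a,b)$. Proposition 5.3 realizes it by a strongly self-absorbing Kirchberg action $D$.

The module $K_*^G(F_a)_{\mathfrak p}$ is $P=R_{\mathfrak p}[a^{-1}]/R_{\mathfrak p}$, in odd degree. Since $a,b$ is a regular sequence in the maximal ideal, $b$ acts injectively on $P$, and the class of $a^{-1}$ is not in $bP$. Consequently
$$K_0^G(F)_{\mathfrak p}=P[b^{-1}]/P\ne0,\qquad K_1^G(F)_{\mathfrak p}=0.$$
This torsion module maps to zero in the domain $R_{\mathfrak p}$. The exact sequence
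$$0\to K_1^G(E)\to K_0^G(F)\to R$$
then gives $K_1^G(D)\ne0$. The conjecture with $B=\mathbb C$ would force $K_1^G(D)=0$.

*The circle.* In $R(\mathbb T)=\mathbb Z[t^{\pm1}]$, take $a=3$ and $b=1+t$. The same calculation works without localizing and gives
$$K_0^{\mathbb T}(D)=R,\qquad K_1^{\mathbb T}(D)=\frac{R[(ab)^{-1}]}{R[a^{-1}]+R[b^{-1}]}\neq0.$$
On restriction to the trivial group, $a$ and $b$ become the coprime integers $3$ and $2$, so $F$ restricts to zero. The unit $\mathbb C\to D$ is therefore a $KK$-equivalence. By the Kirchberg–Phillips theorem, $D\cong\mathcal O_\infty$. ∎

## 7. Countable amenable groups

Let $G$ now be a countable discrete amenable group. Call a $G$-algebra *locally bootstrap* if its restriction to each finite subgroup $H$ lies in $\mathcal B_H$.

An *admissible family* assigns a generalization-closed set $U_H\subset\operatorname{Spec}R(H)$ to each finite subgroup $H$, subject to the following condition. Whenever $gLg^{-1}\subset H$, the set $U_L$ is the preimage of $U_H$ under the induced map $\operatorname{Spec}R(L)\to\operatorname{Spec}R(H)$.

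**Theorem E.** *The map $D\mapsto(\operatorname{supp}\operatorname{Res}_HD)_H$ is a bijection from the cocycle conjugacy classes of locally bootstrap, strongly self-absorbing, outer $G$-actions on Kirchberg algebras to the admissible families.*

*Proof.* We use the following consequence of the Higson–Kasparov theorem [MN, Theorem 8.5]: a morphism in $KK^G$ is invertible if its restriction to every finite subgroup is invertible.

Restrictions of strongly self-absorbing actions are strongly self-absorbing. By Theorem A and Corollary 4.3, the supports form an admissible family. This family is invariant under cocycle conjugacy.

If $D$ and $D'$ give the same family, the maps $D\to D\otimes D'\leftarrow D'$ are $KK^H$-equivalences for all finite $H$, as in Proposition 5.2. They are therefore $KK^G$-equivalences, and (K3) gives a cocycle conjugacy.

Now let $(U_H)$ be admissible, and put
$$\mathcal C=\{\operatorname{Ind}_H^GC_{\mathfrak p}: H\text{ finite},\ \mathfrak p\notin U_H\}.$$
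For discrete groups, induction is left adjoint to restriction [MN]. So Lemma 5.1 applies and gives a triangle $F\to\mathbf 1\to E$. The object $E$ is equivalent to a nuclear algebra.

Fix a finite subgroup $L$. The restriction to $L$ of $\operatorname{Ind}_H^GC_{\mathfrak p}$ is a direct sum of objects $\operatorname{Ind}_J^LZ$. Here $J=L\cap gHg^{-1}$, and $Z$ is the restriction to $J$ of a conjugate of $C_{\mathfrak p}$. In particular, $F$ and $E$ are locally bootstrap.

Let $\mathfrak r\in U_L$. By Corollary 4.3 and admissibility, $Z$ is supported outside $U_J$, whereas $\operatorname{Res}_J\kappa_{\mathfrak r}$ is supported inside $U_J$. Their tensor product vanishes. By (1), it follows that $\operatorname{Res}_LF\otimes\kappa_{\mathfrak r}=0$.

Let $\mathfrak r\notin U_L$, and choose a primitive pair $(S,\mathfrak q)$ in $L$ over $\mathfrak r$. Then $\mathfrak q\notin U_S$. The adjunction, (3) and localization at $\mathfrak q$ give $K_*^S(\operatorname{Res}_SE\otimes\kappa_{\mathfrak q})=0$. The object $\operatorname{Res}_SE\otimes\kappa_{\mathfrak q}$ lies in $\operatorname{Loc}(\mathbf 1)$ by Lemma 4.4, so it is zero. Hence $\mathfrak r\notin\operatorname{supp}\operatorname{Res}_LE$.

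Thus $\operatorname{Res}_LE$ is an idempotent with support $U_L$ for every finite $L$. So $E$ is an idempotent in $KK^G$, and Proposition 5.3 provides the required action. ∎
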